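\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\GC}{G_{\mathbb C}}
\newcommand{\GP}{G'_{\mathbb C}}
\newcommand{\HC}{H_{\mathbb C}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
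\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\OO}{\mathbb O}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Two-sided multiplicity estimates for restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the largest multiplicity in the restriction of an arbitrary irreducible representation of a real reductive algebraic group to a reductive subgroup, up to a constant factor depending only on the two groups. The answer is a product of ``successive minima'' of the annihilator.

As applications, we characterize all families of irreducible representations with uniformly bounded multiplicities, extend Kobayashi's criterion for $H$-distinguished representations from symmetric spaces to all quasi-affine homogeneous spaces, and find the exact growth exponent when the criterion fails.
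\end{abstract}

\section{Introduction}

Kobayashi and Oshima \cite{KO13} showed that the boundedness of multiplicities in the branching laws of a pair of reductive groups depends only on their complexifications. Kobayashi \cite{K22a} refined this to families of small representations, and Kitagawa \cite{Ki21} to a single representation. These criteria decide whether the multiplicities are bounded. This article determines how large they are.

Let $\GC\supset\GP$ be connected complex reductive algebraic groups. Let $G\supset G'$ be real forms, that is, open subgroups of the groups of real points. German letters denote \emph{complex} Lie algebras. We write $\Irr(G)$ for the set of irreducible Casselman--Wallach representations of $G$, and put
\[
 m(\Pi|_{G'}):=\sup_{\pi\in\Irr(G')}\dim\Hom_{G'}(\Pi|_{G'},\pi)
 \qquad(\Pi\in\Irr(G)).
\]
For a closed subgroup $H$, let $\Irr(G)_H$ be the set of $\Pi\in\Irr(G)$ having a non-zero continuous $H$-invariant linear form. Let $U=U(\fg)$ be the enveloping algebra and $\cN\subset\fg^*$ the nilpotent cone. The associated variety of the primitive ideal $\Ann\Pi\subset U$ is the closure of one orbit $\OO_\Pi\subset\cN$ \cite{Jo85}.

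The two criteria closest to our work are the following.

\smallskip\noindent
{\bf Distinguished representations} \cite[Thm.~1.4]{K22a}. If $(G,H)$ is a symmetric pair, then $m(\Pi|_{G'})$ is bounded on $\Irr(G)_H$ if and only if a certain flag variety $\GC/B_{G/H}$ is $\GP$-spherical.

\smallskip\noindent
{\bf A single representation} \cite[Thm.~1.1]{Ki21}. One has $m(\Pi|_{G'})<\infty$ if and only if $\GP$ acts coisotropically on $\OO_\Pi$.

\smallskip
The orbit $\OO_\Pi$ does not control the size of $m(\Pi|_{G'})$: it is zero for every finite-dimensional $\Pi$. Kobayashi \cite[Problems 1.1, 1.2]{K22a} asked for subsets of $\Irr(G)$ on which $m(\Pi|_{G'})$ is bounded, and for a criterion in the case of $\Irr(G)_H$. We treat a quantitative form of these questions.

\begin{prob}\label{prob}
Find the order of magnitude of $m(\Pi|_{G'})$, uniformly in $\Pi\in\Irr(G)$.
\end{prob}

Throughout, $C$ denotes a positive constant depending only on $(G,G')$, which may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

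Let $\OO\subset\cN$ be a $\GC$-orbit and $x\in\OO$ a general point. The \emph{complexity} $c(\OO)$ is half the rank of the symplectic form on the skew-orthogonal complement of $\fg'x$ in $T_x\OO$. Thus $c(\OO)=0$ means that the action is coisotropic. For a closed $\GC$-stable set $X\subset\cN$, let $c(X)$ be the largest complexity of an orbit in $X$.

For a parabolic subgroup $Q\subset\GC$, let $c(Q)$ be the codimension in $\GC/Q$ of a general orbit of a Borel subgroup of $\GP$. It equals the complexity of the Richardson orbit of $Q$, because $T^*(\GC/Q)$ is generically a finite covering of that orbit and has corank $2c(Q)$; see \cite{Kn90} and \cite[\S8]{Ti11}.

\begin{definition}[Successive minima]
For $\Pi\in\Irr(G)$ and $k\ge1$, let $\cV_k(\Pi)$ be the common zero set in $\cN$ of the principal symbols of all elements of $\Ann\Pi$ of order at most $k$. For $j\ge1$ we set
\[
 k_j(\Pi):=\inf\{k\ge1: c(\cV_k(\Pi))<j\}\in\{1,2,\dots,\infty\}.
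\]
\end{definition}

The sets $\cV_k(\Pi)$ decrease to $\overline{\OO_\Pi}$. One has $k_1\ge k_2\ge\cdots$, and $k_j=1$ for $j>c(\cN)$. Our main result solves Problem \ref{prob}.

\begin{theorem}\label{thm:main}
There exists $C>0$, depending only on $(G,G')$, such that for every $\Pi\in\Irr(G)$
\[
 C^{-1}\prod_{j\ge1}k_j(\Pi)\ \le\ m(\Pi|_{G'})\ \le\ C\prod_{j\ge1}k_j(\Pi).
\]
\end{theorem}

Since $k_1\le\prod_jk_j\le k_1^{c(\cN)}$, this describes all bounded families.

\begin{corollary}
The following conditions on a subset $\Omega\subset\Irr(G)$ are equivalent:
\begin{enumerate}
\item[\rm(i)] $\sup_{\Pi\in\Omega}m(\Pi|_{G'})<\infty$.
\item[\rm(ii)] There exists $k$ such that, for every $\Pi\in\Omega$, the group $\GP$ acts coisotropically on every orbit in $\cV_k(\Pi)$.
\end{enumerate}
\end{corollary}

The product can be expressed through the infinitesimal character. Fix a Cartan subalgebra $\ft\subset\fg$ and a positive system, and identify $\fg^*$ with $\fg$. Let $\lambda\in\ft^*$ be the infinitesimal character of $I=\Ann\Pi$, chosen with dominant real part. Number the simple roots $\alpha_1,\dots,\alpha_l$ so that the numbers
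\[
 N_i:=1+\re\langle\lambda,\alpha_i^\vee\rangle
\]
satisfy $N_1\ge\dots\ge N_l$, and put $N_0:=\infty$, $N_{l+1}:=1$. For $0\le i\le l$, let $Q_i$ be the standard parabolic subgroup, with Lie algebra $\fq_i=\fl_i+\fu_i$, whose Levi factor has simple roots $\alpha_{i+1},\dots,\alpha_l$. Let $M$ be the Verma module of highest weight $\lambda-\rho$, and $M_i\subset M$ the $\fl_i$-submodule generated by the highest weight vector. We define
\begin{equation}\label{eq:Xi}
 J_i:=\Ann_{U(\fl_i)}\bigl(M_i/(M_i\cap IM)\bigr),\qquad
 X_i:=\GC\cdot(\cV(J_i)+\fu_i)\subset\cN,
\end{equation}
where $\cV(\cdot)$ denotes the associated variety. One has $X_0=\overline{\OO_\Pi}$.

\begin{theorem}[Explicit form]\label{thm:explicit}
For all $\Pi\in\Irr(G)$ with $m(\Pi|_{G'})<\infty$,
\[
 m(\Pi|_{G'})\asymp\prod_{i=1}^{l}\Bigl(\frac{N_i}{N_{i+1}}\Bigr)^{c(X_i)}.
\]
If $\Pi$ is finite-dimensional, then $c(X_i)=c(Q_i)$.
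\end{theorem}

We now return to distinguished representations. By an \emph{algebraic subgroup} $H\subset G$ we mean one that is open in the real points of its Zariski closure $\HC$. The homogeneous space $\GC/\HC$ is quasi-affine if, for instance, $H$ is reductive or unipotent. In the quasi-affine case, let $\Theta_H$ be the set of simple roots orthogonal to all highest weights in $\CC[\GC/\HC]$. Let $B_{G/H}$ be the standard parabolic subgroup whose Levi factor has simple roots $\Theta_H$. For a symmetric pair this is Kobayashi's group, by the Cartan--Helgason theorem \cite[\S\S2.5--2.6]{K22a}.

\begin{theorem}[Distinguished representations]\label{thm:H}
Let $H\subset G$ be an algebraic subgroup with $\GC/\HC$ quasi-affine, and put $c:=c(B_{G/H})$.
\begin{enumerate}
\item[\rm(1)] There exists $C_H>0$ such that every $\Pi\in\Irr(G)_H$ satisfies either $m(\Pi|_{G'})=\infty$ or $m(\Pi|_{G'})\le C_HN_1^{\,c}$.
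\item[\rm(2)] The exponent $c$ is optimal. It is attained on a sequence of finite-dimensional representations in $\Irr(G)_H$.
\item[\rm(3)] $\sup_{\Pi\in\Irr(G)_H}m(\Pi|_{G'})<\infty$ if and only if $\GC/B_{G/H}$ is $\GP$-spherical.
\end{enumerate}
\end{theorem}

For symmetric pairs, (3) is Kobayashi's criterion, and (1) and (2) give the rate at which boundedness fails. Section \ref{sec:ex} shows that without quasi-affineness no criterion in terms of the complexified groups exists. It also shows that the hypothesis can be dropped if $H$ is allowed to act by a character.

Our starting point is Kitagawa's theorem \cite{Ki21,Ki23} that $m(\Pi|_{G'})$ is comparable to the PI degree of $(U/I)^{\GP}$. The qualitative statement (3) can also be deduced from that theorem and \cite{VK78}. What is new here is the evaluation of this PI degree for every primitive ideal. Other boundedness results for small representations are in \cite{AG21,K22b,K23,Pe18}. For finite-dimensional representations, the role of complexity as a growth exponent is known; see Timashev \cite{Ti04}.

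The key idea is that between the scales $N_{i+1}$ and $N_i$, the ideal $I$ cannot be distinguished from a primitive ideal with associated variety $X_i$. A B\'ezout estimate then gives the upper bound. For the lower bound we compare the growth of $(U/I)^{\GP}$ with that of the image of the center of $U(\fg')$.

Several tools come from elsewhere. The ideals $J_i$ are an instance of the restriction of primitive ideals of Barbasch--Vogan \cite{BV83}. Section \ref{sec:growth} uses ideas of Gabber (see \cite{Bj89}), Vogan \cite{Vo91} and Okounkov \cite{Ok96}. The scale-by-scale treatment of Hilbert functions is modeled on Chardin--Philippon \cite{CP99}.

\medskip\noindent
{\bf Organization of the paper.}
Section \ref{sec:prelim} reduces the problem to algebra. Section \ref{sec:growth} proves two growth estimates for primitive quotients. Sections \ref{sec:approx} and \ref{sec:center} describe a primitive ideal at a given scale. The main theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:ex} contains examples.

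\section{Preliminaries on invariant algebras}\label{sec:prelim}

\subsection{Notation}
We write $U_{\le k}$ for the standard filtration, and use the same subscript for the filtrations induced on subalgebras and their quotients. Put $S=\gr U=\CC[\fg^*]$. The ideal of a closed set $X$ is denoted by $\cI(X)$. Let $Z'$ be the center of $U(\fg')$. We identify both $Z'$ and $\gr Z'$ with $S(\ft')^{W'}$, where $\ft'$ is a Cartan subalgebra of $\fg'$ with Weyl group $W'$.

The \emph{height} of a simple module of the adjoint group $G_{\rm ad}$ of $\GC$ is the height of its highest weight, that is, the sum of its coefficients in the simple roots. For a rational $G_{\rm ad}$-module $E$, let $E_{[k]}$ be the sum of the simple submodules of height at most $k$. Heights are subadditive under tensor products. By Kostant \cite{Ko63}, a simple module of height $k$ occurs in $\CC[\cN]$ with finite multiplicity, and only in degrees at most $k$. Hence, if $A$ is a quotient of $U$ with an infinitesimal character, then for the adjoint action
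\begin{equation}\label{eq:height}
 A_{[k]}\subset A_{\le k}\subset A_{[Ck]}.
\end{equation}

\subsection{Complexity of nilpotent orbits}
Let $X=\overline\OO$ be a nilpotent orbit closure. Restriction of linear forms induces
\[
 \psi\colon X\git\GP\longrightarrow\fg'^*\git\GP=\ft'^*/W'.
\]
Let $\Psi(X)\subset\ft'^*$ be the preimage of the closure of the image of $\psi$. Put $D(X)=\dim X\git\GP$ and $r(X)=\dim\Psi(X)$.

\begin{proposition}[Losev]\label{prop:losev}
One has $\dim\psi^{-1}(0)=D(X)-r(X)=2c(\OO)$. In particular $c(X)=c(\OO)$. Moreover, there are homogeneous $f_1,\dots,f_{2c(X)}\in S^{\GP}$ such that $\det(\{f_i,f_j\})$ is not identically zero on $X$.
\end{proposition}

\begin{proof}
The normalization of $X$ is a finite union of coverings of coadjoint orbits. By \cite[Thm.~1.2.9]{Lo09}, its regular $\GP$-invariants generate the field of rational invariants. So at a general point $x$, the Hamiltonian vector fields of $S^{\GP}$ span the skew-orthogonal complement of $\fg'x$, which has dimension $D(X)$. The radical of this space has dimension $r(X)$ by \cite[Prop.~3.1.7]{Lo09}. This gives $D(X)-r(X)=2c(\OO)$ and the functions $f_i$. All non-empty fibers of $\psi$ have dimension $D(X)-r(X)$ by \cite[Thm.~1.2.3]{Lo09}. Finally, $\dim\psi^{-1}(0)$ is monotone in $X$, so $c(X)=c(\OO)$.
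\end{proof}

\subsection{Reduction to the invariant algebra}
For $I=\Ann\Pi$ put $\cA=(U/I)^{\GP}$, and set
\[
 d(I):=\sup\{\dim E: E\text{ a simple $\cA$-module}\},\qquad
 \delta(I):=\sup_{\fm}\dim\cA/\fm\cA,
\]
where $\fm$ runs over the maximal ideals of $Z'$. Choose maximal compact subgroups $K'\subset K$ of $G'\subset G$.

\begin{fact}[Kitagawa]\label{fact:kit}
\begin{enumerate}
\item[\rm(1)] \cite[Thm.~1.1 and the estimate following it]{Ki21}. One has $m(\Pi|_{G'})<\infty$ if and only if $c(\OO_\Pi)=0$. The PI degree of $\cA$, and hence $d(I)$, is at most $m(\Pi|_{G'})$.
\item[\rm(2)] \cite[Thm.~7.18]{Ki23}. If $V$ and $V'$ range over Harish-Chandra modules of $G$ and $G'$ of bounded length, then the $U^{\GP}$-modules $H_0(\fg',K';V\otimes V')$ have bounded length.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:delta}
If $c(\OO_\Pi)=0$, then $\gr\cA$ is finite over $\gr Z'$, and $m(\Pi|_{G'})^2\asymp\delta(I)$.
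\end{lemma}

\begin{proof}
The fiber $\psi^{-1}(0)$ is a point, so finiteness follows from the graded Nakayama lemma. The space $\Hom_{G'}(\Pi,\pi)$ embeds in the dual of $H_0(\fg',K';\Pi_K\otimes\pi_{K'}^\vee)$. Thus Fact \ref{fact:kit} gives $m(\Pi|_{G'})\asymp d(I)$. Burnside's theorem gives $d(I)^2\le\delta(I)$.

For the converse, apply Fact \ref{fact:kit}(2) to $\GC\supset\GP$, regarded as real groups. Take the Harish-Chandra bimodules $U/I$ and $U(\fg')/\fm U(\fg')$. Their lengths are bounded, being at most those of Verma modules (Fact \ref{fact:BG}(1) below). The space $H_0$ is the space of adjoint $\fg'$-coinvariants of $U/(I+U\fm)$, which is $\cA/\fm\cA$. So $\cA/\fm\cA$ has bounded length as an $\cA$-bimodule. Its composition factors have dimension at most $d(I)^2$, whence $\delta(I)\lesssim d(I)^2$.
\end{proof}

\subsection{A B\'ezout estimate}

\begin{lemma}\label{lem:bezout}
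Let $R$ be a finitely generated commutative graded algebra with $R_0=\CC$. Let $\mathfrak j_0\supset\dots\supset\mathfrak j_q$ be proper homogeneous ideals. Put $e_a=\dim R/\mathfrak j_a$ and $e_{q+1}=\dim R$. There is a constant $C_R$, depending only on these data, with the following property. If a homogeneous ideal $\mathfrak b$ contains $\mathfrak j_a^{n_a}$ for every $a$, then
\[
 \dim(R/\mathfrak b)_{\le k}\le C_R\,k^{e_0}\prod_{a=0}^q n_a^{e_{a+1}-e_a}\qquad(k\ge1).
\]
\end{lemma}

\begin{proof}
By prime avoidance, choose a homogeneous system of parameters $f_{e_{q+1}},\dots,f_1$, in this order, with $f_j\in\mathfrak j_a$ when $e_a<j\le e_{a+1}$. Then $R$ is finite over $\CC[f_1,\dots,f_{e_{q+1}}]$, and $f_j^{n_a}\in\mathfrak b$ for these $j$. Now count monomials.
\end{proof}

\section{Growth results for primitive quotients}\label{sec:growth}

In this section $P$ is a primitive ideal, $A=U/P$, and $X=\cV(P)=\overline\OO$. We put
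\[
 h_P(k):=\dim (A_{[k]})^{\GP}.
\]
The estimates below are uniform in $P$. Recall that every non-zero ideal of $A$ contains a regular element, by Goldie's theorem.

\begin{lemma}\label{lem:pure}
The left $U$-module $A$ has an exhaustive, separated, $\GC$-stable $\mathbb Z$-filtration $\cF$ with the following property. The $S$-module $\gr^\cF\! A$ has a finite $\GC$-stable filtration, each of whose subquotients embeds in the module of sections of a homogeneous vector bundle over $\OO$.
\end{lemma}

\begin{proof}
Let $F$ be a good $\GC$-stable filtration, and let $\mathcal T\subset\gr^F\!A$ consist of the elements supported on $\partial\OO=X\setminus\OO$. Define $F'_k\subset F_{k+1}$ to be the preimage of $\mathcal T_{k+1}$. Then $F'$ is again good and $\GC$-stable. The natural map $\gr^F\!A\to\gr^{F'}\!A$ has kernel $\mathcal T$, and its cokernel is a shift of $\mathcal T$.

Iterate this construction from the standard filtration, and let $\cF$ be the union of the resulting filtrations. Then $\gr^\cF\!A$ is the direct limit of their graded modules. It has no non-zero element supported on $\partial\OO$, and on $\fg^*\setminus\partial\OO$ it agrees with the coherent sheaf $\mathcal G$ defined by $\gr A$. So it embeds in $\Gamma(\mathcal G)$. Filtering $\mathcal G$ by the powers of $\cI(X)$ gives the required finite filtration.

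Finally, $\bigcap_k\cF_k$ is a two-sided ideal whose associated graded module is killed by $\gr A\to\gr^\cF\!A$. So it is supported on $\partial\OO$. It therefore contains no regular element, and is zero.
\end{proof}

\begin{proposition}\label{prop:growth}
For $1\le k\le k'$ one has $h_P(k')\gtrsim(k'/k)^{D(X)}h_P(k)$.
\end{proposition}

\begin{proof}
The isotypic components of $A$ are finite-dimensional, so $A\simeq\gr^\cF\!A$ as a $\GC$-module. It suffices to treat one subquotient $\mathcal Q$ in Lemma \ref{lem:pure}. An orbit map $G_{\rm ad}\to\OO$ gives an embedding $\CC[X]\subset\CC[G_{\rm ad}]$, and an equivariant $\CC[X]$-linear embedding $\mathcal Q\subset\CC[G_{\rm ad}]\otimes\CC^b$ for some $b$.

In coordinates on the big cell, the elements of $\CC[G_{\rm ad}]_{[k]}$ are Laurent polynomials with all exponents in $[-C_1k,C_1k]$, where $C_1$ depends only on $\GC$. Order the products of monomials and basis vectors of $\CC^b$ lexicographically. The dimension of a finite-dimensional subspace is then the number of its leading terms.

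Put $D=D(X)$. The $\GP$-invariants in $\CC[X]$ of degree at most $k$ have $\gtrsim k^D$ distinct leading exponents, all in a box of side $\lesssim k$. Hence there are invariants $f_1,\dots,f_D$ with linearly independent leading exponents. Fix them once for each $X$.

Let $p$ be the least integer exceeding $2C_1k$. The subspaces
\[
 f_1^{p\beta_1}\cdots f_D^{p\beta_D}\,(\mathcal Q_{[k]})^{\GP},\qquad 0\le\beta_j<n,
\]
have pairwise disjoint sets of leading terms, and they lie in $(\mathcal Q_{[Cnk]})^{\GP}$. Thus $h_P(Cnk)\ge n^Dh_P(k)$ for all integers $n\ge1$. Since $h_P$ is non-decreasing, the claim follows.
\end{proof}

\begin{proposition}\label{prop:indep}
For $k\ge1$ one has
\[
 k^{2c(X)}\dim\bigl(Z'/(P\cap Z')\bigr)_{\le k}\lesssim\dim(A_{\le Ck})^{\GP}.
\]
\end{proposition}

\begin{proof}
Lift the functions $f_i$ of Proposition \ref{prop:losev} to $x_i\in U^{\GP}$. It suffices to show that the ordered monomials $x^\beta$ are linearly independent over the image of $Z'$ in $A$.

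A non-trivial relation would give a relation $\sum_\beta f^\beta\sigma_\beta=0$ in $\gr^\cF\!A$, in which the $\sigma_\beta$ are non-zero symbols of elements of that image. Since $\cF$ is $\GC$-stable, $[U_{\le j},\cF_k]\subset\cF_{k+j-1}$. So $\operatorname{ad}x_i$ induces an operator $\theta_i$ on $\gr^\cF\!A$ satisfying
\[
 \theta_i(f\sigma)=\{f_i,f\}\sigma+f\theta_i(\sigma),\qquad\theta_i(\sigma_\beta)=0.
\]
By Lemma \ref{lem:pure}, $\det(\{f_i,f_j\})$ acts injectively on $\gr^\cF\!A$. After inverting it, suitable combinations $\partial_j$ of the $\theta_i$ satisfy $\partial_jf_i=\delta_{ij}$ and $\partial_j\sigma_\beta=0$. Apply $\partial^\beta$ for an index $\beta$ of maximal total degree in the relation. This gives $\beta!\,\sigma_\beta=0$, a contradiction.
\end{proof}

\section{A primitive ideal at a given scale}\label{sec:approx}

We return to $I=\Ann\Pi$ and the notation \eqref{eq:Xi}. Call an index $i\in\{0,\dots,l\}$ a \emph{gap} if $N_i\ge\kappa N_{i+1}$. Here $\kappa$ is a constant, fixed below, that depends only on $\fg$. The index $0$ is always a gap.

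\begin{theorem}\label{thm:scale}
Let $i$ be a gap, and put $t=N_i$, $s=N_{i+1}$. There are a primitive ideal $\widetilde P\subset I$ and a positive integer $n\lesssim s$ such that:
\begin{enumerate}
\item[\rm(1)] $\cV(\widetilde P)=X_i$, and $(U/\widetilde P)_{[t/2]}\to(U/I)_{[t/2]}$ is bijective;
\item[\rm(2)] $\cI(X_i)^n\subset\gr\widetilde P$;
\item[\rm(3)] $\cI(\Psi(X_i))^n\subset\gr(\widetilde P\cap Z')$, where the ideal on the left is taken in $\gr Z'$.
\end{enumerate}
Moreover, $X_i\subset X_{i'}$ for gaps $i<i'$.
\end{theorem}

Part (3) is proved in Section \ref{sec:center}, and the rest in this section. We drop the index from $\fl_i$, $\fu_i$, $\fq_i$ and $J_i$, and write $M_\fl$ for $M_i$. Let $\Theta$ be the set of simple roots of $\fl$, and $W_\Theta$ its Weyl group. Then $M_\fl$ is the sum of the weight spaces of $M$ with weights in $\lambda-\rho+\mathbb Z\Theta$.

Suppose that $\lambda-w\lambda$ lies in the root lattice. A reduced expression $w=s_{\beta_1}\cdots s_{\beta_p}$ gives
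\[
 \lambda-w\lambda=\sum_j\re\langle\lambda,\beta_j^\vee\rangle\,s_{\beta_1}\cdots s_{\beta_{j-1}}\beta_j,
\]
a non-negative combination of positive roots. Hence there is a constant $C_0\ge2$, depending only on $\fg$, such that:
\begin{enumerate}
\item[(a)] if $w\in W_\Theta$, the simple $\fg$-module with extremal weight $w\lambda-\lambda$ has height at most $C_0s$;
\item[(b)] if $w\notin W_\Theta$, the weight $\lambda-w\lambda$ has height at least $t-1$.
\end{enumerate}
We take $\kappa=2C_0$, so that $C_0s\le t/2$, and $t/2<t-1$ for $i>0$.

\subsection{Ideals and the dominant Verma module}
Put $U_\lambda=U/\Ann M$, and let $L(\xi)$ be the simple module of highest weight $\xi-\rho$. We identify ideals of $U_\lambda$ with their preimages in $U$, except that $\mathfrak k_{[k]}$ is always formed inside $U_\lambda$.

\begin{fact}[{\cite[\S\S3--5]{BG80}, \cite[Kap.~6--7]{Ja83}}]\label{fact:BG}
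Let $E$ be a finite-dimensional $G_{\rm ad}$-module.
\begin{enumerate}
\item[\rm(1)] Every ideal $\mathfrak k$ of $U_\lambda$ equals $\Ann(M/\mathfrak kM)$.
\item[\rm(2)] The module $E\otimes M$ is projective in category $\mathcal O$. Every $\fg$-map $E\otimes M\to M$ is induced by a $G_{\rm ad}$-map $E\to U_\lambda$.
\item[\rm(3)] If $L(\xi)$ is a quotient of $E\otimes M$ for some $E$, then it is one for the simple module $E$ with extremal weight $\xi-\lambda$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:gen}
An ideal $\mathfrak k\subset U_\lambda$ is generated by its simple adjoint submodules with extremal weights $\xi-\lambda$, where $L(\xi)$ runs over the simple quotients of $\mathfrak kM$.
\end{lemma}

\begin{proof}
Let $\mathfrak k_1$ be the ideal they generate. If $\mathfrak k_1\ne\mathfrak k$, then $\mathfrak kM/\mathfrak k_1M$ has a simple quotient $L(\xi)$. The module $\mathfrak kM$ is a quotient of some $E\otimes M$. By Fact \ref{fact:BG}(3) and projectivity, some map $E'\otimes M\to\mathfrak kM$, with $E'$ simple of extremal weight $\xi-\lambda$, is non-zero in $L(\xi)$. By (1) and (2) it comes from a map $E'\to\mathfrak k$. Its image therefore lies in $\mathfrak k_1M$, a contradiction.
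\end{proof}

Fact \ref{fact:BG} and Lemma \ref{lem:gen} also apply to $\fl$ and $M_\fl$.

\subsection{Approximation by an induced ideal}
For an ideal $\mathfrak j\subset U(\fl)$, let $\Ind\mathfrak j$ be the annihilator of $U\otimes_{U(\fq)}\mathcal L$, where $\mathcal L$ is any $\fl$-module with annihilator $\mathfrak j$. It is independent of $\mathcal L$ and monotone in $\mathfrak j$ \cite[5.1.7]{Di77}.

\begin{lemma}\label{lem:lift}
If $\mathfrak j\supset\Ann M_\fl$, then $(\Ind\mathfrak j)M=U\mathfrak jM_\fl$, and $\Ind\mathfrak j$ is generated in $U_\lambda$ by $(\Ind\mathfrak j)_{[C_0s]}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gen}, $\mathfrak j$ is generated modulo $\Ann M_\fl$ by simple adjoint submodules $F$ with extremal weights $w\lambda-\lambda$, $w\in W_\Theta$. Given such an $F$, let $E$ be the simple $\fg$-module with the same extremal weight. By (a) it has height at most $C_0s$. The $\fl$-module $F$ is a direct summand of the subspace $E^0\subset E$ on which the center of $\fl$ acts by zero.

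The module $E\otimes M$ has a filtration with quotients $U\otimes_{U(\fq)}(E^\chi\otimes M_\fl)$, where the $E^\chi$ are the weight spaces of the center of $\fl$. For $\chi\ne0$, such a quotient is filtered by Verma modules with parameters $\lambda+\gamma$, where $\gamma\notin\mathbb Z\Theta$ is a weight of $E$. By (b), none of these parameters is conjugate to $\lambda$. So $E\otimes M$ and $U\otimes_{U(\fq)}(E^0\otimes M_\fl)$ have the same component of generalized infinitesimal character $\lambda$.

Inducing the map $E^0\otimes M_\fl\to F\otimes M_\fl\to M_\fl$ therefore gives a map $E\otimes M\to M$ with image $UFM_\fl$. It comes from a map $E\to U_\lambda$. The images of all these maps generate an ideal $\mathfrak k$ with $\mathfrak kM=U\mathfrak jM_\fl$. Since $M/\mathfrak kM$ is induced from $M_\fl/\mathfrak jM_\fl$, Fact \ref{fact:BG}(1) gives $\mathfrak k=\Ind\mathfrak j$.
\end{proof}

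\begin{proof}[Proof of Theorem \ref{thm:scale}(1) and of the last assertion]
Put
\[
 P:=\Ind J=\Ann\bigl(M/U(M_\fl\cap IM)\bigr).
\]
Then $P\subset I$, with equality if $i=0$. The module $I_{[t/2]}M$ is generated by vectors whose weights lie below $\lambda-\rho$ by height at most $t/2$. By (b), its simple quotients are of the form $L(w\lambda)$ with $w\in W_\Theta$. So it is generated by its intersection with $M_\fl$, and hence $I_{[t/2]}\subset P$. Together with Lemma \ref{lem:lift}, this shows:
\begin{equation}\label{eq:top}
\begin{gathered}
 P\text{ is the ideal of $U_\lambda$ generated by }I_{[t/2]};\\
 \text{every simple quotient of $PM$ is $L(w\lambda)$ with }w\in W_\Theta.
\end{gathered}
\end{equation}

The ideal $J$ is prime. Indeed, suppose that $\mathfrak j_1\mathfrak j_2\subset J$ with $\mathfrak j_1,\mathfrak j_2\supset J$. Exactness of induction gives $(\Ind\mathfrak j_1)(\Ind\mathfrak j_2)\subset P\subset I$, so $\Ind\mathfrak j_a\subset I$ for $a=1$ or $2$. Lemma \ref{lem:lift} then gives $\mathfrak j_aM_\fl\subset IM$, that is, $\mathfrak j_a\subset J$.

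Consequently $J$ is the annihilator of a composition factor $\mathcal L$ of $M_\fl$, and $P=\Ann\mathcal M$ for $\mathcal M=U\otimes_{U(\fq)}\mathcal L$. For any module $\mathcal M$ in category $\mathcal O$, the variety $\cV(\Ann\mathcal M)$ equals $\GC\cdot\cV(\mathcal M)$ and has dimension $2\dim\cV(\mathcal M)$; see \cite[III, \S4]{BB} and \cite[Kap.~10]{Ja83}. Here $\cV(\mathcal M)=\cV(\mathcal L)+\fu$, so $\cV(P)=X_i$. This variety is irreducible because $\cV(J)$ is. The inclusions $X_i\subset X_{i'}$ now follow from \eqref{eq:top}.

By Gabber's theorem \cite{Bj89}, the simple module $\mathcal L$ has a good filtration for which all associated primes of $\gr\mathcal L$ have the same dimension. The same then holds for $\gr\mathcal M=S(\fg/\fq)\otimes\gr\mathcal L$. So every non-zero submodule of $\mathcal M$ has the same Gelfand--Kirillov dimension as $\mathcal M$. Call a composition factor \emph{large} if it has this dimension.

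Take a composition series $(\mathcal M_j)$. Let $\mathfrak k_j$ be the product, from the bottom up, of the annihilators of the large factors of $\mathcal M_j$. We claim that $\mathfrak k_j\mathcal M_j=0$. If $\mathcal M_j/\mathcal M_{j-1}$ is large, this follows by induction. Otherwise $\mathfrak k_j=\mathfrak k_{j-1}$ is generated by a finite-dimensional adjoint submodule $E$. Then $\mathfrak k_j\mathcal M_j$ is a quotient of $E\otimes(\mathcal M_j/\mathcal M_{j-1})$, so it has smaller dimension than $\mathcal M$ and vanishes.

Since $I$ is prime and contains $P$, it contains the annihilator $\widetilde P$ of some large factor. We have $P\subset\widetilde P\subset I$ and $\dim\cV(\widetilde P)=\dim X_i$. Now (1) follows from the irreducibility of $X_i$ and \eqref{eq:top}.
\end{proof}

\subsection{Translation to a bounded parameter}\label{subsec:transl}
Let $\omega_\alpha$ be the fundamental weights. Define
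\[
 \nu:=\sum_{\alpha\in\Theta}\max\bigl(0,\lceil\re\langle\lambda,\alpha^\vee\rangle\rceil-1\bigr)\,\omega_\alpha,
 \qquad\lambda^0:=\lambda-\nu,
\]
and let $V_\nu$ be the simple module of highest weight $\nu$. Then $0\le\re\langle\lambda^0,\alpha^\vee\rangle\le1$ for $\alpha\in\Theta$. The weights $\lambda$ and $\lambda^0$ are dominant and have the same singular roots.

By the translation principle \cite[\S4]{BG80}, \cite{Ja83}, the $\lambda$-component $T$ of the functor $V_\nu\otimes-$ is a Morita equivalence from $U_{\lambda^0}$ to $U_\lambda$. It sends the Verma module $M^0$ with parameter $\lambda^0$ to $M$, and $L(w\lambda^0)$ to $L(w\lambda)$ whenever $w\lambda-\lambda$ is in the root lattice. It is given by mutually inverse bimodules
\[
 B=EU=UE,\qquad B'=E'U=UE',
\]
where $E\simeq V_\nu$ and $E'\simeq V_\nu^*$ are adjoint submodules. Ideals correspond by $\mathfrak k=B\mathfrak k^0B'$. This correspondence preserves primitivity and associated varieties, and $T(\mathfrak k^0M^0)=\mathfrak kM$.

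\begin{proof}[Proof of Theorem \ref{thm:scale}(2)]
By \eqref{eq:top}, the simple quotients of $P^0M^0$ are $L(w\lambda^0)$ with $w\in W_\Theta$. The weights $w\lambda^0-\lambda^0$ which occur are bounded. By Lemma \ref{lem:gen} and \eqref{eq:height}, the left ideal $P^0\subset U$ is therefore generated in degree at most $C$.

The degrees in a Gr\"obner basis of a left ideal of $U$ are bounded in terms of $\dim\fg$ and the degrees of its generators \cite{AL09}. So $\gr P^0$ is generated in degree at most $C$. The effective Nullstellensatz \cite{Kol88} now gives
\begin{equation}\label{eq:base}
 \cI(X_i)^{n_0}\subset\gr P^0\quad\text{with }n_0\lesssim1.
\end{equation}

Put $A=U/P\simeq B\otimes_U(U/P^0)\otimes_UB'$. Let $\Phi_k\subset A$ be the image of $E\otimes(U/P^0)_{\le k}\otimes E'$. Then $\Phi_k=U_{\le k}\Phi_0$, and the constituents of $\Phi_0$ have height $\lesssim s$. We draw three conclusions.

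First, $\Phi_k\subset A_{\le k+Cs}$ by \eqref{eq:height}. Second, $\gr^\Phi\!A$ is a quotient of $\CC[\cN]\otimes\Phi_0$, whose $\GC$-invariants have degree $\lesssim s$. Hence $1\in\Phi_{Cs}$. Third, for $u\in U_{\le j}$ and $b\in E$ one has $ub-bu\in EU_{\le j-1}$. Hence $u\Phi_k\subset\Phi_{k+j-1}$ if moreover $u\in P^0$.

Let $u_1,\dots,u_n\in P^0$ have total degree $j$. By these three facts, the image of $u_1\cdots u_n$ in $A$ lies in $A_{\le j-n+2Cs}$. So the product of their symbols lies in $\gr P$ as soon as $n>2Cs$. Thus $(\gr P^0)^n\subset\gr P\subset\gr\widetilde P$ for such $n$, and (2) follows from \eqref{eq:base}.
\end{proof}

\section{Estimates for the center of $U(\fg')$}\label{sec:center}

Fix a $W'$-stable lattice $\Lambda'\subset\ft'^*$, commensurable with the character lattice, which contains the $\ft'$-weights of $U$ and of all $V_\nu$. For $y\in\ft'^*$, let $\fm_y\subset Z'$ be the corresponding maximal ideal.

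Let $E$ be a finite-dimensional semisimple $\fg'$-module. Kostant's theorem \cite[Thm.~5.1]{Ko75} states that for $z\in Z'$, the element $\prod_\gamma(z-z(y+\gamma))$ annihilates the tensor product of $E$ with any module of infinitesimal character $y$. The product is over the distinct weights $\gamma$ of $E$.

At most $|W'|$ of the points $y+\gamma$ define any given character $\chi$ of $Z'$. So $(z-\chi(z))^{|W'|}$ annihilates the generalized $\chi$-eigenspace if $z$ separates these characters, and hence, by density, for all $z$. We obtain:

\begin{lemma}\label{lem:kostant}
Let $A$ be a quotient of $U$, and let $\mathcal M=V_\nu\otimes(A/A\fm_y)$, where $\nu=0$ is allowed. Then $Z'$ acts locally finitely on $\mathcal M$, with generalized characters in $y+\Lambda'$. If $z\in Z'$ vanishes at all characters which occur, then $z^{|W'|}\mathcal M=0$.
\end{lemma}

In the next two lemmas, $P$ is any primitive ideal, $A=U/P$, and $Y\subset\ft'^*$ is the zero set of $P\cap Z'$. That $Y$ is a union of affine subspaces is due to Kitagawa \cite{Ki24}. We give a proof, since we also need a faithful module and a count of the subspaces.

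\begin{lemma}\label{lem:affine}
There is $y\in Y$ such that $A/A\fm_y$ is a faithful $A$-module. There is a subspace $\fa$, spanned by elements of $\Lambda'$, such that $Y$ is a finite union of translates of the subspaces $w\fa$, $w\in W'$.
\end{lemma}

\begin{proof}
Let $Y_1$ be a component of $Y$ of maximal dimension, and $\mathfrak p$ the corresponding minimal prime of $\bar Z=Z'/(P\cap Z')$. Let $A_{\mathfrak p}$ be the localization of the right $\bar Z$-module $A$.

The prime ring $A$ has finite length as a bimodule, so it has a smallest non-zero ideal $\Sigma$, and $\Sigma^2=\Sigma$. Since $\Sigma$ contains a regular element, $\Sigma A_{\mathfrak p}\ne0$. As $\mathfrak p$ acts nilpotently on $A_{\mathfrak p}$, it follows that $\Sigma A_{\mathfrak p}\not\subset A_{\mathfrak p}\mathfrak p$. So some $b\in\Sigma$ is non-zero in $A_{\mathfrak p}/A_{\mathfrak p}\mathfrak p$.

Now $A$ is a countable increasing union of finitely generated $\bar Z$-modules. Apply generic freeness over $\bar Z/\mathfrak p$ to each of them. We find that $b\notin A\fm_y$ for all $y\in Y_1$ outside a countable union of proper subvarieties. For these $y$, the module $A/A\fm_y$ is faithful. We may also choose $y$ so that, for $w\in W'$ and $\gamma\in\Lambda'$, the condition $wy+\gamma\in Y$ implies $wY_1+\gamma\subset Y$.

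By Lemma \ref{lem:kostant} and faithfulness, $Y$ is the Zariski closure of $Y\cap(W'y+\Lambda')$. For each point $wy+\gamma$ of this set, $wY_1+\gamma$ is one of the finitely many components of $Y$. So for fixed $w$, these $\gamma$ form finitely many cosets of $w\Gamma$, where $\Gamma=\{\gamma\in\Lambda':Y_1+\gamma=Y_1\}$. Take $\fa$ to be the span of $\Gamma$.
\end{proof}

Consider families $\phi=(\phi_w)_{w\in W'}$ of linear forms on $\ft'^*$, integral on $\Lambda'$, with $\phi_w|_{w\fa}=0$. Put
\[
 g_\phi:=\prod_{w,w'\in W'}w'\phi_w\in S(\ft')^{W'}.
\]
The common zero set of the $g_\phi$ is $W'\fa$. Indeed, if $\xi\notin W'\fa$, each $\phi_w$ can be chosen to vanish nowhere on $W'\xi$. We use the following observation, for $g_\phi\neq0$.
\begin{enumerate}
\item[$(*)$] If $Y'=\bigcup_wY'_w$ and $\phi_w$ takes at most $n$ values on $Y'_w$, then some $z\in Z'$ with symbol $g_\phi^n$ vanishes on $Y'$.
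\end{enumerate}
To see this, take the product of the $W'$-translates of $\prod_w\prod_{j=1}^n(\phi_w-a_{w,j})$, where the $a_{w,j}$ include those values.

\begin{lemma}\label{lem:count}
Let $X=\cV(P)$, and suppose that $\cI(X)^{n_0}\subset\gr P$. Then $W'\fa=\Psi(X)$, and the number of components of $Y$ is bounded in terms of $(G,G')$ and $n_0$.
\end{lemma}

\begin{proof}
By $(*)$ applied to $Y$, a power of each $g_\phi$ lies in $\gr(P\cap Z')$. So $\Psi(X)\subset W'\fa$.

Let $b$ be the number of components of $Y$. For large $k$ one has $\dim\bar Z_{\le k}\gtrsim b\,k^{\dim\fa}$. On the other hand, $(S/\cI(X)^{n_0})^{\GP}$ has Krull dimension $D(X)$. Propositions \ref{prop:indep} and \ref{prop:losev} therefore give
\[
 \dim\bar Z_{\le k}\le C(n_0)\,k^{D(X)-2c(X)}=C(n_0)\,k^{r(X)}.
\]
Hence $\dim\fa=r(X)$ and $b\lesssim C(n_0)$. The closed $W'$-stable set $\Psi(X)$ has the same dimension as $W'\fa$, so the two are equal.
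\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}(3)]
Let $\widetilde P^0\supset P^0$ correspond to $\widetilde P$ as in Section \ref{subsec:transl}. By \eqref{eq:base}, Lemmas \ref{lem:affine} and \ref{lem:count} apply to $\widetilde P^0$ with $n_0\lesssim1$. So its set $Y$ consists of a bounded number of translates of the $w\fa$, and $W'\fa=\Psi(X_i)$. Let $\mathcal M^0$ be the faithful $U/\widetilde P^0$-module of Lemma \ref{lem:affine}. Then $\widetilde P$ is the annihilator of $T\mathcal M^0$, which is a direct summand of $V_\nu\otimes\mathcal M^0$.

By Kostant's theorem, the characters of $Z'$ in $V_\nu\otimes\mathcal M^0$ lie in $Y+\operatorname{wt}(V_\nu)$, where $\operatorname{wt}$ denotes the set of $\ft'$-weights. There are finitely many possibilities for $\fa$. For each, fix finitely many non-zero $g_\phi$ with common zero set $W'\fa$. Each of the forms $\phi_w$ takes $\lesssim s$ values on $\operatorname{wt}(V_\nu)$, and is constant on every translate of $w\fa$.

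By $(*)$ and Lemma \ref{lem:kostant}, $g_\phi^n\in\gr(\widetilde P\cap Z')$ for some $n\lesssim s$. These $g_\phi$ generate an ideal containing a fixed power of $\cI(\Psi(X_i))$, which proves (3).
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:explicit} and \ref{thm:H}}\label{sec:proof}

Let $0=i_0<\dots<i_q$ be the gaps, and put $t_a=N_{i_a}$, $s_a=N_{i_a+1}$. The ratios $N_i/N_{i+1}$ at all other indices are bounded. So $t_a\le s_{a-1}\lesssim t_a$ for $a\ge1$, and $s_q\asymp1$. Write $c_a$, $D_a$, $r_a$ for the invariants of $X_{i_a}$; thus $D_a-r_a=2c_a$. For a sequence $e=(e_a)$, put
\[
 \Xi(e):=\prod_{a=1}^q(t_a/s_a)^{e_a}.
\]
When $n_a\lesssim s_a$, the conclusion of Lemma \ref{lem:bezout} becomes
\begin{equation}\label{eq:bez}
 \dim(R/\mathfrak b)_{\le k}\lesssim(k/s_0)^{e_0}\,\Xi(e).
\end{equation}
The constant is uniform in the applications below, because only finitely many chains of orbit closures occur.

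\subsection{Proof of Theorem \ref{thm:explicit}}
By Fact \ref{fact:kit}, $c_0=0$. The product in the theorem is comparable to $\Xi(c)$. By Lemma \ref{lem:delta}, it suffices to prove $\delta(I)\asymp\Xi(2c)$.

\smallskip\noindent
{\bf Upper bound.} Let $R$ be the quotient of $S^{\GP}$ by the ideal generated by the elements of positive degree in $\gr Z'$. Let $\mathfrak j_a$ and $\mathfrak b$ be the images in $R$ of $\cI(X_{i_a})^{\GP}$ and $(\gr I)^{\GP}$. By Proposition \ref{prop:losev}, $\dim R/\mathfrak j_a=2c_a$. By Theorem \ref{thm:scale}(2), $\mathfrak b\supset\mathfrak j_a^{n_a}$ with $n_a\lesssim s_a$. For every $\fm$, the algebra $\gr(\cA/\fm\cA)$ is a quotient of $R/\mathfrak b$. So \eqref{eq:bez} gives $\delta(I)\lesssim\Xi(2c)$.

\smallskip\noindent
{\bf Lower bound.} Let $a\ge1$. By Theorem \ref{thm:scale}(1), the function $h_I$ agrees up to $t_a/2$ with $h_{\widetilde P}$, where $\cV(\widetilde P)=X_{i_a}$. Proposition \ref{prop:growth} for $\widetilde P$ gives
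\[
 h_I(s_{a-1})\ge h_I(t_a/2)\gtrsim(t_a/s_a)^{D_a}h_I(s_a).
\]
Multiply these inequalities, use $h_I(s_q)\ge1$, and apply Proposition \ref{prop:growth} to $I$ itself. With \eqref{eq:height} we obtain
\begin{equation}\label{eq:low}
 \dim\cA_{\le k}\ge h_I(k)\gtrsim(k/s_0)^{D_0}\,\Xi(D)\qquad(k\ge s_0).
\end{equation}
Put $\bar Z=Z'/(I\cap Z')$. Theorem \ref{thm:scale}(3) and \eqref{eq:bez}, now with $R=\gr Z'$, give
\begin{equation}\label{eq:up}
 \dim\bar Z_{\le k}\lesssim(k/s_0)^{r_0}\,\Xi(r).
\end{equation}

The finite $\bar Z$-module $\cA$ is locally generated by $\delta(I)$ elements. By Forster's theorem \cite{Fo64}, it is generated by $\delta(I)+\dim\ft'$ elements. Its filtration is good over $Z'$ by Lemma \ref{lem:delta}. Hence, for some $k_0$ depending on $I$,
\[
 \dim\cA_{\le k}\le(\delta(I)+\dim\ft')\dim\bar Z_{\le k+k_0}.
\]
Insert \eqref{eq:low} and \eqref{eq:up}, and let $k\to\infty$. Since $D_0=r_0$ and $\delta(I)\ge1$, we get $\delta(I)\gtrsim\Xi(D-r)=\Xi(2c)$.

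Finally, if $\Pi$ is finite-dimensional, then so is $M/IM$. Hence $\cV(J_i)=\{0\}$, and $X_i$ is the closure of the Richardson orbit of $Q_i$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
If $c_0>0$, then $k_1(\Pi)=\infty$, and $m(\Pi|_{G'})=\infty$ by Fact \ref{fact:kit}. Suppose $c_0=0$. Theorem \ref{thm:scale}(2) gives $\cV_k(\Pi)\subset X_{i_a}$ for $k\ge Cs_a$. Theorem \ref{thm:scale}(1) and \eqref{eq:height} give $\cV_k(\Pi)\supset X_{i_a}$ for $k\le t_a/C$. Consequently
\begin{equation}\label{eq:kj}
 k_j(\Pi)\asymp t_a\quad(c_{a-1}<j\le c_a),\qquad k_j(\Pi)\asymp1\quad(j>c_q).
\end{equation}
Thus $\prod_jk_j(\Pi)\asymp\prod_{a=1}^qt_a^{c_a-c_{a-1}}\asymp\Xi(c)\asymp m(\Pi|_{G'})$. \qed

\subsection{Proof of Theorem \ref{thm:H}}
Let $Q^-$ be the parabolic subgroup opposite to $B_{G/H}$. Let $\fu^-$ be the nilradical of its Lie algebra, and $\mathfrak z$ the center of its Levi subalgebra. The ring $\CC[\GC/[Q^-,Q^-]]$ contains every simple $\GC$-module whose highest weight is orthogonal to $\Theta_H$. So its annihilator $I_H\subset U$ annihilates $\CC[\GC/\HC]$.

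A differential operator on a smooth quasi-affine variety which kills all regular functions is zero. Hence $I_H$ annihilates $C^\infty(G/H)$. Every $\Pi\in\Irr(G)_H$ embeds in $C^\infty(G/H)$, so $I_H\subset\Ann\Pi$.

The algebra $U/I_H$ embeds in the algebra of differential operators on $\GC/[Q^-,Q^-]$ commuting with the torus $Q^-/[Q^-,Q^-]$. Their symbols are functions on $\GC\times_{Q^-}(\mathfrak z+\fu^-)$, which is proper over $\fg^*$. So this algebra is a finitely generated $U$-module, and $\cV(I_H)\subset\GC\cdot(\mathfrak z+\fu^-)$; compare \cite[I]{BB}. The intersection of the latter set with $\cN$ is the closure of the Richardson orbit of $B_{G/H}$, which has complexity $c$.

Since $\gr I_H$ is finitely generated, there is a constant $k_H$ such that $c(\cV_{k_H}(\Pi))\le c$ for all $\Pi\in\Irr(G)_H$. That is,
\[
 k_j(\Pi)\le k_H\qquad(j>c).
\]
If $c=0$, Theorem \ref{thm:main} shows that $m(\Pi|_{G'})$ is bounded on $\Irr(G)_H$. For any $c$, if $m(\Pi|_{G'})<\infty$, then $k_j(\Pi)\lesssim N_1$ by \eqref{eq:kj}. This proves (1) and the ``if'' part of (3).

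The highest weights of $\CC[\GC/\HC]$ form a semigroup. So one of them, $\gamma$, is orthogonal to no simple root outside $\Theta_H$. The simple module $\Pi_n$ of highest weight $n\gamma$ belongs to $\Irr(G)_H$. By Theorem \ref{thm:explicit}, $m(\Pi_n|_{G'})/n^c$ lies between two positive constants. This proves (2) and the ``only if'' part of (3). \qed

\section{Examples and some perspectives}\label{sec:ex}

\begin{example}[Tensor products]
Let $G=SL(2,\mathbb R)^n$ with $n\ge3$, and let $G'$ be the diagonal subgroup. Let $\Pi$ be the outer tensor product of irreducible representations of dimensions $\infty\ge d_1\ge\dots\ge d_n$. Then $\cV_k(\Pi)$ is the product of the nilpotent cones of the factors with $d_i>k$. A product of $p$ such cones has complexity $\max(0,p-2)$. So $k_j(\Pi)=d_{j+2}$ for $j\le n-2$, and
\[
 m(\Pi|_{G'})\asymp d_3d_4\cdots d_n.
\]
\end{example}

\begin{example}[A symmetric triple]
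Let $(G,H,G')=(SU(3),U(2),SO(3))$. The full flag variety has complexity one, and the two projective planes are spherical. For the representation $\Pi$ of highest weight $a\omega_1+b\omega_2$, Theorem \ref{thm:explicit} gives $m(\Pi|_{G'})\asymp1+\min(a,b)$. The $H$-distinguished case $a=b$ agrees with the linear growth computed in \cite[Ex.~9.5]{K22a}.
\end{example}

\begin{example}[A non-symmetric subgroup]
Let $G=SL(n,\mathbb R)$ and $G'=SO(p,n-p)$. Let $H$ be the pointwise stabilizer of $k$ independent vectors, where $2k<n$. Up to duality, $\GC/B_{G/H}$ is the variety of flags of subspaces of dimensions $1,\dots,k$ in $\CC^n$. Its open $\GP$-orbit is a finite quotient of $SO(n,\CC)/SO(n-k,\CC)$, which has complexity $k(k-1)/2$. This is the exact growth exponent of the finite values of $m(\Pi|_{G'})$ on $\Irr(G)_H$.
\end{example}

\begin{remark}[Arbitrary algebraic subgroups]
Quasi-affineness cannot simply be omitted from Theorem \ref{thm:H}. Take $G=SL(2,\mathbb R)$ and $G'=\{e\}$, and let $B$ be the upper triangular subgroup. Then $\Irr(G)_B$ consists of the trivial representation. For the identity component $B_0$, the set $\Irr(G)_{B_0}$ contains the irreducible principal series realized on odd functions of degree zero on $\mathbb R^2\setminus\{0\}$. So boundedness holds for $B$ and fails for $B_0$, although they have the same Zariski closure.

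The hypothesis disappears if characters are allowed. For any algebraic subgroup $H$, let $H^1\subset H$ be the common kernel of the algebraic characters of $\HC$. Then $\GC/H^1_\CC$ is quasi-affine \cite[\S3]{Ti11}. Let $\Omega$ be the set of $\Pi\in\Irr(G)$ with a non-zero continuous linear form on which $H$ acts by a character of $H/H^1$. Then $\Omega\subset\Irr(G)_{H^1}$. Since $H/H^1$ is abelian, $\Omega$ contains every finite-dimensional member of $\Irr(G)_{H^1}$. So all three parts of Theorem \ref{thm:H} hold for $\Omega$, with $B_{G/H^1}$ in place of $B_{G/H}$.
\end{remark}

Two questions are not addressed here. Our method does not give the best constant in Theorem \ref{thm:main}. It also gives no estimate for an individual multiplicity $\dim\Hom_{G'}(\Pi|_{G'},\pi)$ when $m(\Pi|_{G'})=\infty$; even its finiteness then depends on the real forms \cite{KO13}.

\end{document}
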